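# Robust undecidability for finitely presented groups and linear system games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Slofstra proved that it is undecidable whether a linear system game has a perfect commuting-operator strategy, but his theorem provides no gap. We show that the problem remains undecidable when the commuting-operator value is promised to be either $1$ or at most a fixed constant $s<1$. More precisely, $\mathrm{LIN\text{-}MIP}^{co}_{1,s}=\mathrm{coRE}$. We deduce this from a robust form of the Novikov–Boone theorem. We construct a finitely presented group and a family of words whose triviality is undecidable, although the trivial ones are close to the identity, with only polynomial loss, in every approximate representation in a tracial von Neumann algebra.

## 1. Introduction

Linear system games were introduced by Cleve and Mittal [5]. By a theorem of Cleve, Liu and Slofstra [4], such a game has a perfect commuting-operator strategy exactly when the distinguished involution of its solution group is nontrivial. Slofstra [20] embedded arbitrary finitely presented groups into solution groups and concluded that this property is undecidable. The gap obtained from his argument is governed by a Dehn function, so the argument gives no computable bound on it.

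For general nonlocal games, a constant gap is provided by $\mathrm{MIP}^*=\mathrm{RE}$ [10] for finite-dimensional strategies and by Lin's theorem $\mathrm{MIP}^{co}=\mathrm{coRE}$ [13] for commuting-operator strategies. The games in these theorems are not linear. Taller and Vidick [22] proved that the finite-dimensional value of linear system games is RE-hard to approximate, with imperfect completeness. Perfect completeness was recently achieved in [24]. The soundness in [24] concerns finite-dimensional strategies, and its instances can even be chosen to have a perfect commuting-operator strategy in both cases. This leaves the question whether Slofstra's original problem is undecidable with a gap.

In this work, we answer this question affirmatively. There is a constant $s<1$ for which it is coRE-complete to distinguish succinctly given linear system games of commuting-operator value $1$ from those of value at most $s$, see Theorem 7.2. This strengthens both Slofstra's undecidability theorem and Lin's theorem.

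The underlying result is about groups. We construct a finitely presented group $U$ and, in polynomial time, a word $w_M$ for every Turing machine $M$. If $M$ does not halt, then $w_M\neq1$. If $M$ halts, then
$$\|\pi(w_M)-1\|_2\le \mathrm{poly}(|M|)\,\varepsilon$$
whenever $\pi$ assigns to the generators unitaries in a tracial von Neumann algebra that satisfy the defining relations up to $\varepsilon$, see Theorem 6.4. In contrast, the number of relations needed to derive $w_M=1$ has no computable bound.

The proof uses the idea of recursive compression from [10, 13], but neither their theorems nor their protocols. The $K$-th power of a linear system amplifies its error by a fixed power of $K$. We test this power by relations of description length polylogarithmic in $K$, losing only a much smaller power of $K$. A quantitative Higman embedding then places all these tests in one finitely presented group, including the tests for systems that describe this group itself.

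After the preliminaries in Section 2, we prove a stability theorem for elementary abelian $2$-groups in Section 3 and the amplification theorem in Section 4. Section 5 contains the reductions between linear systems and presentations. The group $U$ is constructed in Section 6, and Section 7 deals with games.

## 2. Preliminaries

Throughout, $\mathcal M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $\|x\|=\tau(x^*x)^{1/2}$. Corners $p\mathcal Mp$ carry their normalized trace. A *symmetry* is a self-adjoint unitary, a *contraction* has operator norm at most $1$, and $[x,y]=xy-yx$. We put $\operatorname{sgn}(0)=1$.

For a finite family $\xi=(\xi_i)$ we write $\|\xi\|^2=\sum_i\|\xi_i\|^2$, and we call $\xi$ a *row contraction* if $\sum_i\xi_i\xi_i^*\le1$. We use freely that multiplication by a contraction, possibly a rectangular one, does not increase $\|\cdot\|$. Constants in $O(\cdot)$ are absolute, and those in $O_k(\cdot)$ depend only on $k$.

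**Definition 2.1.** An *$\varepsilon$-representation* of a finite presentation $\langle X\mid Y\rangle$ is a homomorphism $\pi$ from the free group on $X$ to the unitary group of some $\mathcal M$ with $\|\pi(y)-1\|\le\varepsilon$ for all $y\in Y$. The *area* of a word is the least number of conjugates of elements of $Y^{\pm1}$ whose product it is. A word $w$ of area $A$ satisfies $\|\pi(w)-1\|\le A\varepsilon$.

**Definition 2.2.** A *linear system* is a finite list of equations $v_1v_2v_3=\beta$, each with three distinct variables and $\beta\in\{\pm1\}$. An *operator solution* assigns symmetries $X_v$ on a nonzero Hilbert space to the variables so that all equations hold. The three operators in an equation then commute. An *$\varepsilon$-solution* assigns symmetries in some $\mathcal M$ so that $\|X_{v_1}X_{v_2}X_{v_3}-\beta\|\le\varepsilon$ for all equations.

A probability distribution on the equations defines a *linear system game*. Alice receives an equation and returns a satisfying assignment. Bob receives one of its three variables, chosen uniformly, and returns a sign. They win if their answers agree. A commuting-operator strategy consists of a unit vector and projective measurements on one Hilbert space, with Alice's operators commuting with Bob's. The supremum of the winning probabilities is $\omega_{co}$. An operator solution yields a strategy that always wins [4].

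A language lies in $\mathrm{LIN\text{-}MIP}^{co}_{1,s}$ if a polynomial-time algorithm maps each input to a circuit sampling the equations of such a game, with $\omega_{co}=1$ for members and $\omega_{co}\le s$ otherwise.

We will need the following three results.

**Theorem 2.3** (Birget, Olshanskii, Rips, Sapir [2]). *A finitely generated group with word problem in NP embeds in a finitely presented group in which the area of a trivial word is bounded by a polynomial in its length.*

**Lemma 2.4** (Connes [6, Lemma 1.2.6]). *Let $T\in\mathcal M$ be positive, let $x\in\mathcal M$ be unitary and put $p_t=1_{(t,\infty)}(T^2)$. Then $\int_0^\infty\|[x,p_t]\|^2\,dt\le2\|T\|\,\|[x,T]\|$.*

**Theorem 2.5** (Marrakchi, de la Salle [15]; see also [14]). *There are absolute constants $C,c>0$ with the following property. Let $p(a,b|x,y)$ be a commuting-operator correlation, with the same finite question and answer sets for both players, and let $\lambda$ be a symmetric distribution on pairs of questions. Suppose that the answers differ with probability at most $\eta$ when both players receive the same question, drawn from the marginal of $\lambda$. Then there are projective measurements $(R^x_a)_a$ in some $(\mathcal M,\tau)$ with*
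$$\mathbb E_{(x,y)\sim\lambda}\sum_{a,b}|p(a,b|x,y)-\tau(R^x_aR^y_b)|\le C\eta^c.$$

The next lemma restricts approximate relations to almost invariant corners.

**Lemma 2.6.** *Let $p\ne0$ be a projection and let $x_1,\dots,x_l$ be unitaries with $\|[x_i,p]\|\le\delta$ and $\|(x_i^2-1)p\|\le\delta$. Then the symmetries $\tilde x_i=\operatorname{sgn}(p\operatorname{Re}(x_i)p)$ of $p\mathcal Mp$ satisfy $\|\tilde x_1\cdots\tilde x_l-x_1\cdots x_lp\|=O(l\delta)$, with the norm taken in $\mathcal M$.*

*Proof.* Put $h=p\operatorname{Re}(x_i)p$. Up to $O(\delta)$ we have $x_i^*p\approx x_ip$, hence $h\approx x_ip$ and $h^2\approx x_ih\approx p$. Since $|\operatorname{sgn}t-t|\le1-t^2$ on $[-1,1]$, we get $\tilde x_i\approx x_ip$. Now replace the factors one at a time, starting from the left. ∎

## 3. Extending almost multilinear families to almost homomorphisms

In this section we prove a variant of the tensor code test of Ji, Natarajan, Vidick, Wright and Yuen [11], which was interpreted as a stability theorem for groups in [3]. We follow their scheme of self-improvement and pasting. As we may assume that every relation has small error, a short proof is possible.

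Fix $k,m\ge1$ and $0<\varepsilon\le1$, and put $V=\mathbb F_2^k$. For $a\in V^j$ let $\otimes a=a_1\otimes\dots\otimes a_j$. For $j=0$ this is the nonzero element of $V^{\otimes0}=\mathbb F_2$. If $\chi$ is a character of $V^{\otimes j}$, we write $\chi(a)=\chi(\otimes a)$. Induction on $j$ shows that
$$\Pr_{a\in V^j}[\chi(a)=-1]\ge2^{-j}\quad\text{for }\chi\ne1.\tag{1}$$
If $a,b\in V^j$ agree outside the $l$-th entry, then $a+_lb$ denotes the tuple obtained from $a$ by replacing $a_l$ with $a_l+b_l$.

**Definition 3.1.** An *$\varepsilon$-multilinear family of order $j$* is a map $f$ from $V^j$ to the symmetries of $\mathcal M$ such that $\|[f(a),f(b)]\|\le\varepsilon$ for all $a,b$, and $\|f(a)f(b)-f(a+_lb)\|\le\varepsilon$ whenever $a+_lb$ is defined.

**Definition 3.2.** A *decoder* for $f$ is a family $T=(T_\chi)$ of positive elements, indexed by the characters of $V^{\otimes j}$, with $E_T:=\sum_\chi T_\chi\le1$. Its *error* is
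$$\operatorname{err}(T)=\max_a\Big(\sum_\chi\|(1-\chi(a)f(a))T_\chi^{1/2}\|^2\Big)^{1/2}.$$

A row contraction $(\xi_i)$ whose entries are labelled by characters $\chi_i$ defines the decoder $T_\chi=\sum_{\chi_i=\chi}\xi_i\xi_i^*$. Its error can be computed with the $\xi_i$ in place of the square roots.

From now on, $f$ is $\varepsilon$-multilinear of order $j\le m$, and we put
$$\nu=8\cdot4^m\sqrt\varepsilon.$$
The first lemma rests on an approximate version of the inequality $\Delta^2\ge\kappa\Delta$, as used by Ozawa [18].

**Lemma 3.3.** *For every decoder $T$ there is a decoder $T'$ with $\operatorname{err}(T')\le\nu$ and $\tau(E_{T'})\ge\tau(E_T)-2\cdot4^m\operatorname{err}(T)^2$.*

*Proof.* On $\bigoplus_\chi L^2(\mathcal M)$ consider the symmetries $s(a)=\bigoplus_\chi\chi(a)f(a)$, the projections $Q_a=(1-s(a))/2$ and the positive contraction $\Delta=\mathbb E_aQ_a$. The set $\mathcal B$ of row contractions is convex and invariant under $\pm s(a)$, hence under $Q_a$ and $1-\Delta$. On vectors in $\mathcal B$, the $s(a)$ satisfy the relations of Definition 3.1 up to $\varepsilon$. Put $e(\xi)=\langle\Delta\xi,\xi\rangle=\mathbb E_a\|Q_a\xi\|^2$.

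*Step 1: For $\xi\in\mathcal B$ we have $\|Q_a\xi\|\le2^j(e(\xi)^{1/2}+\varepsilon)$.*
Let $b\in V^j$. Expanding each entry as $a_l=b_l+(b_l+a_l)$ shows that $s(a)\xi$ is within $2^j\varepsilon$ of
$$\prod_{\omega\in\{0,1\}^j}s\big((b_l+\omega_la_l)_l\big)\,\xi .$$
For uniform $b$, each of the $2^j$ arguments is uniform. The claim follows from the triangle inequality by averaging over $b$.

*Step 2: With $\kappa=(2\cdot4^j)^{-1}$ we have $\|\Delta\xi\|^2\ge\kappa e(\xi)-2\varepsilon$ for $\xi\in\mathcal B$.*
Step 1 applied to $Q_a\xi$ gives $\kappa\|Q_a\xi\|^2\le e(Q_a\xi)+\varepsilon^2$. Moreover,
$$e(Q_a\xi)=\mathbb E_b\langle Q_bQ_a\xi,Q_a\xi\rangle\le\operatorname{Re}\langle\Delta\xi,Q_a\xi\rangle+\varepsilon,$$
because $\|[Q_a,Q_b]\xi\|\le\varepsilon$. Now average over $a$.

*Step 3: Iteration.*
Start with $\xi=(T_\chi^{1/2})$, so that $e(\xi)\le\operatorname{err}(T)^2/4$. As long as $e(\xi)>4\varepsilon/\kappa$, replace $\xi$ by $(1-\Delta)\xi$. Each replacement lowers $\|\xi\|^2$ by at most $2e(\xi)$. By Step 2, it also satisfies
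$$e((1-\Delta)\xi)\le e(\xi)-\|\Delta\xi\|^2\le(1-\kappa/2)e(\xi).$$
Thus the process stops, and the total loss in $\|\xi\|^2$ is at most $\operatorname{err}(T)^2/\kappa$. By Step 1, the final vector defines a decoder of error at most $2^{j+1}(2^j\sqrt{8\varepsilon}+\varepsilon)\le\nu$. ∎

We call a decoder *maximal* if it maximizes $\tau(E_T)$ among the decoders of error at most $\nu$. Maximal decoders exist by weak* compactness.

**Lemma 3.4.** *Let $T$ be maximal, $E=E_T$ and $\lambda\ge\nu$.*

1. *If $T'$ is a decoder of error at most $\lambda$, then $\tau((1-E)^2E_{T'})$ and $\sum_\chi\tau((1-T_\chi)^2T'_\chi)$ are $O(4^m\lambda^2)$.*
2. *If $y$ is a contraction with $\|[y,f(a)]\|\le\lambda$ for all $a$, then $\|[y,E]\|$ and $\|([y,T_\chi])_\chi\|$ are $O(2^m\lambda)$.*
3. *Both $\|E-E^2\|$ and $\|E-\sum_\chi T_\chi^2\|$ are $O(2^m\nu)$.*

*Proof.* Write $\xi_\chi=T_\chi^{1/2}$ and $\xi'_\chi=(T'_\chi)^{1/2}$.

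(1) Since $E=\xi\xi^*$ and $\operatorname{err}(T)\le\nu$, we have $\|[f(a),E]\|\le2\nu$. The family $T_\chi+(1-E)T'_\chi(1-E)$ is a decoder, because $E+(1-E)^2\le1$, and its error is at most $4\lambda$. Lemma 3.3 and maximality give the first bound.

If $\chi(a)\ne\chi'(a)$, then
$$2\xi_\chi^*\xi'_{\chi'}=\big((1-\chi(a)f(a))\xi_\chi\big)^*\xi'_{\chi'}+\xi_\chi^*(1-\chi'(a)f(a))\xi'_{\chi'}.$$
For fixed $a$, the sum of $\|\xi_\chi^*\xi'_{\chi'}\|^2$ over all such pairs is therefore at most $\lambda^2$. Averaging over $a$ and using (1) yields $\sum_{\chi\ne\chi'}\tau(T_\chi T'_{\chi'})\le2^m\lambda^2$. The second bound follows from
$$(1-T_\chi)^2\le2(1-E)^2+2(E-T_\chi).$$

(2) The decoder $yTy^*$ has error at most $2\lambda$. By part 1, $(1-E)yE$ and $((1-T_\chi)yT_\chi)_\chi$ have norm $O(2^m\lambda)$, and the same holds for $y^*$. Now use $[y,x]=(1-x)yx-xy(1-x)$.

(3) Apply part 1 with $T'=T$, and note that $E-\sum_\chi T_\chi^2=\sum_\chi\xi_\chi\cdot\xi_\chi(1-T_\chi)$. ∎

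**Lemma 3.5.** *A maximal decoder $T$ for a family of order $m$ satisfies $1-\tau(E_T)=O_k(64^m\sqrt\varepsilon)$.*

*Proof.* Let $\mu_j$ be the supremum of $1-\tau(E_T)$ over the maximal decoders of $\varepsilon$-multilinear families of order $j$. The spectral projections of a single symmetry show that $\mu_0=0$. Put $\delta=8^m\nu$. We may assume $\delta\le1$, and it suffices to prove
$$\mu_{j+1}\le2\mu_j+O_k(\delta)\qquad(j<m).$$
Let $f$ have order $j+1$. For $b\in V$ choose a maximal decoder $T^b$ for $f(\cdot,b)$, and put $E_b=E_{T^b}$.

*Step 1: The decoders almost commute.*
By Lemma 3.4(2), every value of $f$ commutes with $E_b$ and with the family $T^b$ up to $O(2^m\nu)$. Applying it again with $y=E_c$, we see that $E_c$ commutes with $E_b$ and with $T^b$ up to $O(4^m\nu)$.

*Step 2: Products of decoders.*
For $b_1,\dots,b_n\in V$ with $n\le\max(k,2)$, consider the row contraction
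$$\xi_{\chi_1,\dots,\chi_n}=T^{b_1}_{\chi_1}\cdots T^{b_n}_{\chi_n}.$$
Moving $f(a,b_l)$ past the first $l-1$ factors gives
$$\big\|\big((f(a,b_l)-\chi_l(a))\xi_{\chi_1,\dots,\chi_n}\big)_{\chi_1,\dots,\chi_n}\big\|=O_k(4^m\nu).\tag{2}$$
Moreover, $\xi\xi^*=\Phi_{b_1}\cdots\Phi_{b_n}(1)$, where $\Phi_b(X)=\sum_\chi T^b_\chi XT^b_\chi$ does not increase $\|\cdot\|$. We have
$$\Phi_b(X)=\sum_\chi(T_\chi^b)^2X+\sum_\chi T^b_\chi[X,T^b_\chi].$$
Step 1 and Lemma 3.4(3) therefore yield
$$\|\xi\xi^*-E_{b_1}\cdots E_{b_n}\|=O_k(4^m\nu).\tag{3}$$

*Step 3: The decodable slices form a subspace.*
Apply Step 2 to $(b,c)$ and label the entries by $\chi_1\chi_2$. By (2), this gives a decoder for $f(\cdot,b+c)$ of error $O_k(4^m\nu)$. Lemma 3.4(1) and (3) imply $\|(1-E_{b+c})E_bE_c\|=O_k(\delta)$.

The $2^k$ operators $E_b$ are almost commuting almost projections, so there are commuting projections $p_b$ with $\|p_b-E_b\|=O_k(\delta)$. To construct them one at a time, average $E_b$ over conjugation by the group generated by the previous symmetries $1-2p_c$, and take the spectral projection of $[1/2,1]$.

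Regard the $p_b$ as events in a probability space. Outside an event of probability $O_k(\delta)$, the set $\{b:p_b=1\}$ is closed under addition. There, it is either all of $V$ or misses at least half of $V$. Hence
$$1-\tau\Big(\prod_bp_b\Big)\le2\,\mathbb E_b\tau(1-p_b)+O_k(\delta)\le2\mu_j+O_k(\delta).$$

*Step 4: Pasting.*
Apply Step 2 to a basis of $V$. A tuple $(\chi_1,\dots,\chi_k)$ is then the same as a character of $V^{\otimes j}\otimes V$. By (2) and multilinearity in the last entry, we get a decoder $T'$ for $f$ of error $O_k(4^m\nu)$. By (3) and Step 3, it satisfies $\tau(E_{T'})\ge1-2\mu_j-O_k(\delta)$. Lemma 3.3 reduces its error to $\nu$ at a further loss of $O_k(\delta^2)$. ∎

A map $\varphi$ from $V^{\otimes m}$ to the unitaries of $\mathcal M$ is a *$\delta$-homomorphism* if $\|\varphi(g)\varphi(h)-\varphi(g+h)\|\le\delta$ for all $g,h$. The point of the following theorem is that the base $8$ does not depend on $k$.

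**Theorem 3.6.** *Let $f$ be $\varepsilon$-multilinear of order $m$. There is a $\delta$-homomorphism $\varphi$ with values in the symmetries such that $\|\varphi(\otimes a)-f(a)\|\le\delta$ for all $a$, where $\delta=O_k(8^m\varepsilon^{1/4})$.*

*Proof.* Let $T$ be maximal, $\xi=(T_\chi^{1/2})$ and $D_g=\operatorname{diag}(\chi(g))_\chi$. Put $\varphi_0(g)=\xi D_g\xi^*$. Since
$$(1-\chi(g)\varphi_0(g))^2\le2(1-\chi(g)\varphi_0(g))\le4(1-T_\chi),$$
Lemma 3.4(3) gives $\|\varphi_0(g)\xi-\xi D_g\|^2=O(2^m\nu)$.

Write $\approx$ for equality up to $O_k(8^m\varepsilon^{1/4})$. We obtain $\varphi_0(g)\varphi_0(h)\approx\varphi_0(g+h)$. Lemma 3.5 gives $\varphi_0(0)=E_T\approx1$, and thus $\varphi_0(\otimes a)\approx f(a)E_T\approx f(a)$. Finally, $\varphi_0(g)^2\approx1$, so we can take $\varphi=\operatorname{sgn}\varphi_0$. ∎

Relations on elementary tensors extend to the whole group by a spectral gap argument, as in [19].

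**Lemma 3.7.** *If two $\delta$-homomorphisms $\varphi,\psi$ agree up to $\delta$ on all elementary tensors, then they agree up to $5\cdot2^{m/2}\delta$ everywhere.*

*Proof.* Put $\eta(h)=\varphi(h)^*\psi(h)$. For all $g,h$, the numbers $\|\eta(g+h)-\eta(h)\|$ and $\|\varphi(g)-\psi(g)\|$ differ by at most $2\delta$. Fourier expansion and (1) give
$$4\cdot2^{-m}\,\mathbb E_h\|\eta(h)-\mathbb E\eta\|^2\le\mathbb E_{a,h}\|\eta(\otimes a+h)-\eta(h)\|^2\le9\delta^2.$$
Hence $\mathbb E_h\|\eta(g+h)-\eta(h)\|\le3\cdot2^{m/2}\delta$ for every $g$. ∎

## 4. Amplifying the error of a linear system

Let $L$ be a linear system with variable set $\mathcal V$ and a list $R$ of $N$ equations. For an equation $r$, say $v_1v_2v_3=\beta$, regard $A_r=\{1,v_1,v_2,v_3\}$ as a Klein four-group with product $*$. Its four satisfying assignments are functions $\alpha:A_r\to\{\pm1\}$ with $\alpha(1)=1$, and they are pairwise orthogonal. The sign
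$$s_r(g,h)=\alpha(g)\alpha(h)\alpha(g*h)$$
does not depend on $\alpha$. For $c\in R^K$ we define $A_c$, its product $*$, its satisfying assignments and the sign $s_c$ by taking products over the $K$ coordinates.

**Definition 4.1.** The *$K$-fold test* chooses $c\in R^K$ and $e,h\in A_c$ uniformly. It obtains $g$ from $e$ by replacing each coordinate with $1$ independently with probability $1/2$. The *test error* of a map $f$ from $(\mathcal V\cup\{1\})^K$ to the unitaries of $\mathcal M$ is
$$\mathbb E\,\|f(g)f(h)-s_c(g,h)f(g*h)\|.$$

The next proof is a second moment argument in the spirit of Feige and Kilian [7]. It is followed by a rounding based on Connes' lemma, as in [23].

**Theorem 4.2.** *If some $f$ has test error at most $1/2$, then $L$ has an $O(NK^{-1/4})$-solution.*

*Proof.* Put $\theta=(32N/K)^{1/2}$. We may assume $\theta\le1/2$, since every assignment is a $2$-solution.

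*Step 1: Measurements.*
For a satisfying assignment $\alpha$ of $c$, put $\hat f_c(\alpha)=\mathbb E_{h\in A_c}\alpha(h)f(h)$ and $P^c_\alpha=\hat f_c(\alpha)\hat f_c(\alpha)^*$. By orthogonality,
$$\rho_c(g):=\sum_\alpha\alpha(g)P^c_\alpha=\mathbb E_h\,s_c(g,h)f(g*h)f(h)^*.$$
Thus $\sum_\alpha P_\alpha^c=1$, and $\mathbb E\|\rho_c(g)-f(g)\|\le1/2$ for $(c,g)$ as in the test.

*Step 2: A monotone potential.*
Choose $(c,e)$ as in the test. For $0\le i\le K$ let the *view* be $y=(c_1,\dots,c_i,e_{i+1},\dots,e_K)$. For signs $b=(b_{i+1},\dots,b_K)$, let $T_{y,b}$ be the conditional expectation, given $y$, of the sum of those $P^c_\alpha$ with $\alpha_l(e_l)=b_l$ for all $l>i$. Put
$$F_i=\mathbb E_y\sum_b\|T_{y,b}\|^2\le1.$$
By Parseval's identity in $b$ and Step 1,
$$F_0=\mathbb E\,\big\|\mathbb E[\rho_c(g)\mid e,g]\big\|^2\ge1/4.$$

To compare $F_i$ and $F_{i-1}$, fix a *history*, that is, the view and the signs in all coordinates other than $i$. For $r\in R$ and an assignment $\alpha$ of $r$, let $T^r_\alpha$ be the conditional expectation, given this view and $c_i=r$, of the sum of those $P^c_{\alpha'}$ that have the prescribed signs and $\alpha'_i=\alpha$. For the rest of the proof, $r$ is uniform in $R$ and $g$ is uniform in $A_r$. Put
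$$T^r(g)=\sum_\alpha\alpha(g)T^r_\alpha,\qquad T(g)=\mathbb E[T^r(g)\mid g].$$
The history contributes $\mathbb E_r\|T^r(1)\|^2$ to $F_i$. It contributes
$$\tfrac12\,\mathbb E_g\Big(\big\|\mathbb E[T^r(1)\mid g]\big\|^2+\|T(g)\|^2\Big)$$
to $F_{i-1}$. By Jensen's inequality, the difference is at least $d/2$, where
$$d=\mathbb E_r\|T^r(1)\|^2-\mathbb E_g\|T(g)\|^2=\mathbb E_r\sum_{\alpha\ne\alpha'}\tau(T^r_\alpha T^r_{\alpha'})+\mathbb E_{r,g}\|T^r(g)-T(g)\|^2\ge0.$$

Hence the $F_i$ increase, and some $i$ has $F_i-F_{i-1}\le1/K$. Since $F_i\ge1/4$, some history satisfies $d\le(8/K)\,\mathbb E_r\|T^r(1)\|^2$ with nonzero right-hand side. Fix this history, rescale so that $\mathbb E_r\|T^r(1)\|^2=1$, and put $T=T(1)$. For all $r$ and $g\in A_r$, we then have
$$\sum_{\alpha\ne\alpha'}\tau(T^r_\alpha T^r_{\alpha'})\le\theta^2,\qquad\|T^r(g)-T(g)\|\le\theta,\qquad\tfrac34\le\|T\|^2\le1.$$
In particular, $\|T^r_\alpha\|\le\|T^r(1)\|\le2$.

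*Step 3: Symmetries that almost commute with $T$.*
Put $x_v=\operatorname{sgn}T(v)$, and let $r$ contain $v$. If $-S\le D\le S$, then pairing with the positive and negative parts of $D$ shows $\tau(S|D|)\ge\tau(D^2)$. Thus
$$\big\|T^r(1)-|T^r(v)|\big\|^2\le\|T^r(1)\|^2-\|T^r(v)\|^2\le2\theta^2.$$
The absolute value is $1$-Lipschitz for $\|\cdot\|$ on self-adjoint elements. Therefore $\|T-|T(v)|\|=O(\theta)$, which gives
$$\|[x_v,T]\|=O(\theta),\qquad\|x_vT^r(1)-T^r(v)\|=O(\theta).$$

Multiply the second difference by $T^r(v)$ and take the trace. For $\alpha\ne\alpha'$, Hölder's inequality bounds the trace norm of $T^r_\alpha T^r_{\alpha'}$ by
$$\big(\|T^r_\alpha\|\,\|T^r_{\alpha'}\|\,\tau(T^r_\alpha T^r_{\alpha'})\big)^{1/2}=O(\theta).$$
Discarding these terms, we obtain
$$\sum_\alpha\|x_vT^r_\alpha-\alpha(v)T^r_\alpha\|^2=2\sum_\alpha\tau\big((1-\alpha(v)x_v)(T^r_\alpha)^2\big)=O(\theta).$$
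It follows that $\|(x_{v_1}x_{v_2}x_{v_3}-\beta)T\|^2=O(\theta)$ for every equation.

*Step 4: Passing to a corner.*
The projections $p_t=1_{(t,\infty)}(T^2)$ satisfy $\int_0^\infty p_t\,dt=T^2$. By Lemma 2.4 and Step 3, there is a nonzero $p=p_t$ with
$$\sum_v\|[x_v,p]\|^2+\sum_{r}\|(x_{v_1}x_{v_2}x_{v_3}-\beta)p\|^2=O(N\theta)\,\tau(p).$$
Lemma 2.6 yields an $O(\sqrt{N\theta})$-solution in $p\mathcal Mp$. ∎

## 5. Passing between linear systems and finitely presented groups

We first turn presentations into linear systems with polynomial loss. The gadgets are variations on those of Slofstra [20, 21].

**Lemma 5.1.** *From a finite presentation $P$ and a word $w$, of total size $s$, one can compute in polynomial time a linear system $L(P,w)$ with the following properties.*

1. *If $w$ has order two in the group presented by $P$, then $L(P,w)$ has an operator solution.*
2. *If $L(P,w)$ has an $\varepsilon$-solution, then $P$ has an $\eta$-representation $\pi$ with $\|\pi(w)-1\|\ge1-\eta$, where $\eta=\mathrm{poly}(s)\varepsilon$.*

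*Proof.* *Step 1: Gadgets.*
We list some relations that can be imposed by boundedly many equations with new auxiliary variables.

The equations $pqr=pqr'=1$ and $rr'o=\pm1$ force $o=\pm1$. Thus we may use constants, and hence equalities. An equation $xyz=1$ with new $z$ says that $x$ and $y$ commute.

To impose $(xy)^2=t$, use the magic square equations
$$xx'a=yy'b=xy'c=x'yd=cde=abe'=ee't=1.$$
They imply that $x,y$ commute with $x',y'$, that $e=xy\,y'x'$ and $e'=xy\,x'y'$, and hence that $t=ee'=(xy)^2$. Conversely, suppose that $x$, $y$ and $t=(xy)^2$ are symmetries. Then $t$ commutes with $x$ and $y$. After tensoring the Hilbert space with $\mathbb C^2$, we can solve the equations with
$$x'=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad y'=\begin{pmatrix}1&0\\0&t\end{pmatrix}.$$

Finally, $yzt=1$ together with $(xy)^2=t$ imposes $z=xyx$. This gadget can be solved whenever $z=xyx$ commutes with $y$.

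*Step 2: The system.*
Replace every generator $x$ by a product $x_1x_2$ of two letters, and $x^{-1}$ by $x_2x_1$. Add a letter $j$ and the relator $wj$. For each letter $i$ take variables $i^{(1)},i^{(2)},i^{(3)},i^{(12)}$, and take three more variables $g,h,Z$. Impose, for all letters $i,i'$,
$$i^{(1)}i^{(2)}i^{(12)}=1,\quad i^{(1)}i'^{(2)}=i'^{(2)}i^{(1)},\quad i^{(1)}=g\,i^{(3)}g,\quad i^{(12)}=h\,i^{(3)}h,\quad(Zj^{(2)})^2=-1.$$
For each relator $W=i_1\cdots i_l$, introduce new variables $g_1,\dots,g_l$ and impose $g_q=i_q^{(3)}g_{q-1}i_q^{(3)}$ and $g_l=g$, where $g_0=g$. Do the same with $h$.

*Step 3: Proof of (2).*
The last relations say that $W^{(3)}$ commutes with $g$ and $h$. Hence
$$W^{(1)}=gW^{(3)}g=W^{(3)}=hW^{(3)}h=W^{(12)}=W^{(1)}W^{(2)},$$
so that $W^{(2)}=1$. This derivation uses polynomially many equations. In an $\varepsilon$-solution, $\pi(x)=x_1^{(2)}x_2^{(2)}$ therefore defines a $\mathrm{poly}(s)\varepsilon$-representation with $\pi(w)$ equally close to $j^{(2)}$. Since $Zj^{(2)}Z$ is within $O(\varepsilon)$ of $-j^{(2)}$, we have $\|j^{(2)}-1\|\ge1-O(\varepsilon)$.

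*Step 4: Proof of (1).*
Let the group act on its underlying set $\Omega$ by left multiplication. Every permutation is a product of two permutations of order at most two. So we can represent the letters by such permutations, with $j$ acting as $w$.

Let $I_1,I_2,I_3$ be disjoint countably infinite sets, and put $I_{12}=I_1\cup I_2$. On $\Omega\times(I_{12}\cup I_3)$, let $i^{(q)}$ act as $i$ on $\Omega\times I_q$ and trivially elsewhere. Let $g$ exchange $I_3$ with $I_1$, and let $h$ exchange $I_3$ with $I_{12}$. We regard these permutations as symmetries on the $\ell^2$-space.

Each $g_{q-1}$ maps $\Omega\times I_3$ onto $\Omega\times I_1$. Thus $g_{q-1}i_q^{(3)}g_{q-1}$ commutes with $i_q^{(3)}$, which means that $g_q$ commutes with $g_{q-1}$. The same holds for $h$. Both eigenspaces of $j^{(2)}$ are infinite-dimensional, so some symmetry $Z$ anticommutes with it. All relations of Step 2 hold, and all gadgets can be solved by Step 1. ∎

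Next we combine Theorem 2.3 with Higman's rope trick [9]. Quantitative embeddings of this kind were used for related undecidability questions in [16]. For a binary string $i=i_1\cdots i_l$, define words in four letters $t_0,\dots,t_3$ by
$$c_i=(t_{i_1}\cdots t_{i_l})\,t_2\,(t_{i_1}\cdots t_{i_l})^{-1},\qquad w_i=t_3c_it_3^{-1}c_i^{-1}.$$

**Lemma 5.2.** *Let $G_0=\langle g_i,\ i\in\{0,1\}^*\mid\mathcal R\rangle$, where $\mathcal R$ is a set of words that is decidable in polynomial time. There is a finite presentation, with first generators $t_0,\dots,t_3$, of a group $U$ such that $g_i\mapsto w_i$ embeds $G_0$ in $U$. Moreover, for $r\in\mathcal R$ the area of the substituted word $r(w)$ is bounded by a polynomial in the bit length of $r$.*

*Proof.* *Step 1: Reduction to four generators.*
In $G_0*F(t_0,t_1,t_2)$, both $(c_i)$ and $(g_ic_i)$ are free bases of subgroups. The HNN extension with $t_3c_it_3^{-1}=g_ic_i$ contains $G_0$, and it equals
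$$G=\langle t_0,\dots,t_3\mid r(w),\ r\in\mathcal R\rangle.$$

*Step 2: A group with an easy word problem.*
Let $F$ be free on copies of $t_0,\dots,t_3$ and three more letters $\alpha,\beta,\gamma$. Let $\tilde r$ be the binary code of $r$ written in $\alpha,\beta$, and put
$$z_r=\tilde r\gamma\tilde r^{-1}\,r(w),\qquad F_0=\langle z_r:r\in\mathcal R\rangle.$$
Deleting the letters $t_q$ maps the $z_r$ to distinct members of the free basis $\{u\gamma u^{-1}:u\in F(\alpha,\beta)\}$ of the normal closure of $\gamma$. Membership in $F_0$ can therefore be decided in polynomial time. We delete the $t_q$, rewrite the result in this basis, check that all conjugators encode relators, and compare the corresponding product of the $z_r^{\pm1}$ with the input.

It follows that the double $D=F*_{F_0}F'$ has word problem in P. Indeed, a syllable in $F_0$ can be transferred to the other factor without changing its length, and a word with several syllables, none in $F_0$, is nontrivial. By Theorem 2.3, $D$ embeds in a finitely presented group $H$ with polynomial area bound. We include the generators of $D$ among those of $H$.

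*Step 3: The rope trick.*
Define $\phi:D\to G$ by sending $t_q\in F$ to $t_q$ and all other generators of $F$ and $F'$ to $1$. This is well defined because $\phi(z_r)=r(w)=1$. Let $U$ be the HNN extension of $H\times G$ by a letter $t$ with $tdt^{-1}=d\phi(d)$ for $d\in D$. It contains $G$.

Keep only the relations of $H$, the commutation relations between the generators of $H$ and $G$, and the relations involving $t$ and the generators of $D$. They give $tz_rt^{-1}=z_r\,r(w)$ and $tz'_rt^{-1}=z'_r$ with quadratic area, and $z_r=z'_r$ with polynomial area. Hence they give $r(w)=1$ with polynomial area. In particular, these finitely many relations present $U$. ∎

## 6. A group whose word problem is robustly undecidable

From now on we fix $k=2^{104}$. We identify $V$ with the subsets of $[k]$ and $V^{\otimes n}$ with the subsets of $[k]^n$, so that addition is symmetric difference. Elementary tensors are then boxes $a_1\times\dots\times a_n$. For $a,b\in V^n$ we write $|a|=\prod_l|a_l|$ and $a\cap b=(a_l\cap b_l)_l$.

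A *label* is a triple $\ell=(P,M,n)$. Here $P$ is any finite presentation with first generators $t_0,\dots,t_3$, $M$ is a Turing machine, and $n\ge1$ is written in unary. Put $\ell^+=(P,M,n+1)$.

The generators introduced below are named by binary strings in a fixed polynomial-time encoding. Each label has a generator $j_\ell$, and $w_\ell$ denotes the word in $t_0,\dots,t_3$ attached to its name in Section 5. We put $L_\ell=L(P,w_\ell)$.

Let $h\le\infty$ be the halting time of $M$ on empty input. Let $p\le\infty$ be the halting time of a fixed procedure that enumerates the consequences of $P$ and stops when it finds $w_{(P,M,n')}=1$ for some $n'$. We call $\ell$ *active* if $n<\min(h,p)$. Otherwise, we call it *dead* if $h\le p$ and *free* if $p<h$. Letting such a search race against the machine is the standard device of compression arguments [10, 13].

**Definition 6.1.** The group $G_\ell$ is $\langle j_\ell\mid j_\ell\rangle$ if $\ell$ is dead and $\langle j_\ell\mid j_\ell^2\rangle$ if $\ell$ is free.

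If $\ell$ is active, take a symbol $\sigma$, and symbols $x_v,x'_v,y_v$ for every variable $v$ of $L_{\ell^+}$. The group $G_\ell$ is generated by $j=j_\ell$ and elements $z(a)$, where $z$ is a symbol and $a\in V^n$. Its relations are the following, for all $a,b\in V^n$.

1. $j^2=z(a)^2=1$, and $j$ commutes with $z(a)$.
2. $z(a)$ commutes with $z(b)$, and $z(a)z(b)=z(a+_lb)$ whenever $a+_lb$ is defined.
3. $z(a)$ commutes with $z'(b)$ if $(z,z')$ is $(x_u,x_v)$ with $u,v$ in a common equation, $(x_u,x'_v)$ with arbitrary $u,v$, $(x_v,y_v)$, or $(y_v,\sigma)$.
4. $x_v(a)x'_v(a)y_v(a)=1$. For an equation $v_1v_2v_3=\beta$, the product $x_{v_1}(a)x_{v_2}(a)x_{v_3}(a)$ equals $j$ if $\beta^{|a|}=-1$, and equals $1$ otherwise.
5. $\sigma(b)x_v(a)\sigma(b)=x_v(a)\,y_v(a\cap b)$.

The status of $\ell$ and the system $L_{\ell^+}$ can be computed in polynomial time. So Lemma 5.2 applies to the free product of all $G_\ell$, where unused names are free generators. Let $U$ be the resulting group.

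Labels range over all finite presentations. We may therefore specialize, and **from now on $P$ is the presentation of $U$**. Note that $j_\ell$ and $w_\ell$ have the same order.

**Lemma 6.2.** *If $M$ does not halt, then $w_{(P,M,n)}$ has order two for every $n$. If $M$ halts, then $(P,M,n)$ is active for $n<h$ and dead for $n\ge h$.*

*Proof.* Suppose that $\ell$ is active and that $w_{\ell^+}$ has order two. By Lemma 5.1, $L_{\ell^+}$ has an operator solution $(X_v)$ on a Hilbert space $\mathcal H$. We represent $G_\ell$ on the tensor product of copies of $\mathcal H\otimes\mathcal H$ indexed by $[k]^n$. Let $x_v(a)$, $x'_v(a)$, $y_v(a)$ and $\sigma(a)$ act on each copy in the box $a$ as $X_v\otimes1$, $1\otimes X_v$, $X_v\otimes X_v$ and the flip, respectively, and trivially on the other copies. With $j=-1$, all relations hold. Hence $w_\ell$ has order two.

If $p<h$, then all labels $(P,M,n)$ with $n\ge p$ are free. Downward induction shows that every $w_{(P,M,n)}$ has order two, contradicting the success of the search. Thus $h\le p$, which proves the second claim. If $h=\infty$, then $p=\infty$, so none of these words is trivial. ∎

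**Lemma 6.3.** *There is a constant $c_0$ with the following property. If $M$ halts and $n\ge c_0\log_2(2+|M|)$, then every $\varepsilon$-representation $\pi$ of $P$ satisfies*
$$\|\pi(w_{(P,M,n)})-1\|\le2^{25n}\varepsilon .$$

*Proof.* Put $\ell=(P,M,n)$ and $s=2+|M|+n$. The proof involves finitely many polynomials in $s$, all independent of $M$ and $n$. We choose $c_0$ so that each of them is less than $2^{n-1}$.

By Lemma 5.2, the images under $\pi$ of the generators of $G_\ell$ satisfy its relations up to $\varepsilon_1=\mathrm{poly}(s)\varepsilon$. This proves the claim for dead labels. By Lemma 6.2, it remains to prove it for an active label $\ell$, assuming it for $\ell^+$ and all tracial von Neumann algebras.

*Step 1: Restriction to the corner where $j=-1$.*
By Lemma 2.6, $\pi(w_\ell)$ is within $O(\varepsilon_1)$ of a symmetry $1-2q$. If $\tau(q)^{1/2}\le2^{24n}\varepsilon_1$, then the claim follows. Assume otherwise. Relation 1 and Lemma 2.6 give symmetries $z(a)$ in $q\mathcal Mq$ that satisfy Relations 2–5, with $j=-1$, up to $O(2^{-24n})$ in the normalized norm. We work in this corner and derive a contradiction.

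*Step 2: From boxes to arbitrary subsets.*
For each symbol $z$, Theorem 3.6 gives a $\delta$-homomorphism $\varphi_z$, with values in the symmetries, that agrees with $z$ on boxes up to
$$\delta=O(8^n2^{-6n})=O(2^{-3n}).$$
We now apply Lemma 3.7 repeatedly.

For a pair $(z,z')$ in Relation 3 and a box $T$, compare $\varphi_z$ with its conjugate by $\varphi_{z'}(T)$. Then, for arbitrary $S$, compare $\varphi_{z'}$ with its conjugate by $\varphi_z(S)$. This extends Relation 3 to all subsets $S,T$ with error $O(2^n\delta)$.

Consequently, $\varphi_{x_{v_1}}\varphi_{x_{v_2}}$ and $\varphi_{x_v}\varphi_{x'_v}$ are $O(2^n\delta)$-homomorphisms. As $S\mapsto\beta^{|S|}$ is a character, Relation 4 extends to all subsets with error $O(2^{3n/2}\delta)$.

For a box $T$, both sides of
$$\varphi_\sigma(T)\varphi_{x_v}(S)\varphi_\sigma(T)\approx\varphi_{x_v}(S)\varphi_{y_v}(S\cap T)\tag{4}$$
are $O(2^n\delta)$-homomorphisms in $S$. Thus (4) holds for all $S$ up to $O(2^{3n/2}\delta)$. Rewrite it as
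$$\varphi_{x_v}(S)\varphi_\sigma(T)\varphi_{x_v}(S)\approx\varphi_{y_v}(S\cap T)\varphi_\sigma(T).$$
For fixed $S$, both sides are $O(2^n\delta)$-homomorphisms in $T$. Thus (4) holds for all $S,T$ up to $O(4^n\delta)$. In summary, Relations 3–5 hold for all subsets up to $O(2^{-n})$.

*Step 3: Disjoint subsets almost commute.*
Let $S\cap T=\varnothing$. Up to $O(2^{-n})$, conjugation by $\varphi_\sigma(T)$ fixes $\varphi_{x_u}(S)$ and sends $\varphi_{x_v}(T)$ to $\varphi_{x'_v}(T)$. By Relation 3, we get
$$\|[\varphi_{x_u}(S),\varphi_{x_v}(T)]\|=O(2^{-n})\quad\text{for all variables }u,v.$$

*Step 4: Amplification.*
Let $K=k^n$, and let $N\le\mathrm{poly}(s)$ be the number of equations of $L_{\ell^+}$. Using a fixed order of the variables, put
$$f(g)=\prod_v\varphi_{x_v}(\{i\in[k]^n:g_i=v\}).$$
Given $c\in R^K$ and $g,h\in A_c$, partition the coordinates into at most $16N$ classes according to $(c_i,g_i,h_i)$. Split the factors of $f(g)$, $f(h)$ and $f(g*h)$ along these classes, and sort them by class using Step 3. On a class $B$ with value $(r,u,v)$, Step 2 gives
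$$\varphi_{x_u}(B)\varphi_{x_v}(B)\approx s_r(u,v)^{|B|}\varphi_{x_{u*v}}(B),$$
where $\varphi_{x_1}$ is read as $1$. Altogether, the test error of $f$ is $O(N^22^{-n})\le1/2$.

By Theorem 4.2, $L_{\ell^+}$ has an $O(N2^{-26n})$-solution. Lemma 5.1 turns it into an $\eta$-representation $\pi'$ of $P$ with $\eta=\mathrm{poly}(s)2^{-26n}$ and $\|\pi'(w_{\ell^+})-1\|\ge1-\eta$. The claim for $\ell^+$ now gives
$$1\le(1+2^{25(n+1)})\eta\le\mathrm{poly}(s)2^{-n}<1,$$
a contradiction. ∎

Taking $w_M=w_{(P,M,n)}$ with $n=\lceil c_0\log_2(2+|M|)\rceil$, we obtain the following theorem from Lemmas 6.2 and 6.3.

**Theorem 6.4.** *There are a finite presentation $P$ of a group $U$, a constant $d$ and a polynomial-time computable map $M\mapsto w_M$ from Turing machines to words with the following properties.*

1. *If $M$ does not halt, then $w_M$ has order two in $U$.*
2. *If $M$ halts, then $\|\pi(w_M)-1\|\le(2+|M|)^d\varepsilon$ for every $\varepsilon\ge0$ and every $\varepsilon$-representation $\pi$ of $P$ in any tracial von Neumann algebra.*

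**Remark 6.5.** The group $U$ is not hyperlinear. Otherwise, for every non-halting $M$, a search through unitary matrices with entries in $\mathbb Q(i)$ would find a violation of the inequality in (2), and non-halting would be recursively enumerable. The existence of non-hyperlinear groups is already known, see [24]. See also [8] for an explicit linear system game separating the finite-dimensional and commuting-operator values.

## 7. The commuting-operator value of linear system games

We first pass from strategies to traces.

**Lemma 7.1.** *There are absolute constants $C,c>0$ with the following property. If a commuting-operator strategy wins a linear system game with probability $1-\eta$, then there are symmetries $x_v$ in some $\mathcal M$ with $\mathbb E\|x_{v_1}x_{v_2}x_{v_3}-\beta\|\le C\eta^c$.*

*Proof.* Let $\psi$ be the shared vector, $A^r_v$ Alice's observable for the variable $v$ of the equation $r$, and $B_v$ Bob's observable. Then $\mathbb E\|(A^r_v-B_v)\psi\|^2=4\eta$. For each $v$, let $X_v$ be one of the $A^r_v$ that minimizes $\|(A^r_v-B_v)\psi\|$.

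Let $\phi$ be the state defined by $\psi$ on Alice's von Neumann algebra. Let $\xi$ be its vector in the positive cone of the standard form, on which the algebra acts from the left and from the right. Since $B_v$ commutes with this algebra, Araki's inequality [1] gives, for $A=A^r_v$,
$$\|A\xi-\xi A\|^2\le\|\phi-\phi(A\cdot A)\|\le2\|(A-B_v)\psi\|.$$
Moreover, $\mathbb E\|(A^r_v-X_v)\xi\|^2\le16\eta$.

Consider the correlation in which both players may be asked equations or variables. They share $\xi$ and measure $(A^r_v)_v$ or $X_v$, one from the left and the other from the right. Let $\lambda$ choose $(r,v)$ or $(v,r)$ with equal probability. By the estimates above, the answers are inconsistent with probability $O(\sqrt\eta)$, both under $\lambda$ and on equal questions.

Theorem 2.5 gives measurements in a tracial algebra that are inconsistent under $\lambda$ with probability $O(\eta^{c'})$, for an absolute $c'>0$. Let $x_v$ be the symmetry that is $1$ on the outcome $+1$ for the question $v$ and $-1$ otherwise. On average, it is within $O(\eta^{c'/2})$ of the corresponding observable for the equation $r$. The three observables for $r$ multiply to $\beta$, and the claim follows. ∎

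**Theorem 7.2.** *There is a constant $s<1$ and a polynomial-time algorithm that maps a Turing machine $M$ to a circuit sampling the equations of a linear system game $\mathcal G_M$ with the following properties.*

1. *If $M$ does not halt, then $\mathcal G_M$ has a perfect commuting-operator strategy.*
2. *If $M$ halts, then $\omega_{co}(\mathcal G_M)\le s$.*

*Consequently, $\mathrm{LIN\text{-}MIP}^{co}_{1,s}=\mathrm{coRE}$.*

*Proof.* Put $L=L(P,w_M)$, repeating equations so that their number is a power of two. By Theorem 6.4 and Lemma 5.1, $L$ has an operator solution if $M$ does not halt. If $M$ halts, then $L$ has no $\varepsilon_M$-solution, where $\varepsilon_M$ is a fixed inverse polynomial in $|M|$. By Theorem 4.2, we can choose $K\ge10$, polynomial in $|M|$, such that in the halting case every map has error greater than $1/2$ in the $K$-fold test of $L$.

The game $\mathcal G_M$ has a variable $x_g$ for each $g\in(\mathcal V\cup\{1\})^K$. The referee runs the $K$-fold test and uses the equation
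$$x_gx_hx_{g*h}=s_c(g,h).$$
These three variables fail to be distinct with probability at most $3(5/8)^K$. In that event, the referee instead uses one fixed equation in three additional variables. The sampling takes polynomial time.

If $(X_v)$ is an operator solution of $L$, then $x_g=X_{g_1}\otimes\dots\otimes X_{g_K}$, with $X_1=1$, gives an operator solution of the new system. This proves (1).

If $M$ halts, then every assignment of symmetries in a tracial algebra has average error at least $1/2-6(5/8)^K>1/4$ on the new equations. Lemma 7.1 therefore bounds the losing probability of every commuting-operator strategy from below by an absolute positive constant. This proves (2).

The non-halting problem is coRE-complete, so $\mathrm{coRE}\subseteq\mathrm{LIN\text{-}MIP}^{co}_{1,s}$. Conversely, the Navascués–Pironio–Acín hierarchy [17] computes upper bounds converging to $\omega_{co}$, so the condition $\omega_{co}<1$ is recursively enumerable. ∎

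Since a sampling circuit can be expanded into a table, the theorem also applies to explicitly listed games.

**Corollary 7.3.** *There is a constant $s<1$ such that no algorithm, given a linear system over $\mathbb F_2$ with three variables per equation and a rational distribution on its equations, distinguishes the case that its game has a perfect commuting-operator strategy from the case that its commuting-operator value is at most $s$.*

## References

1. H. Araki, Some properties of modular conjugation operator of von Neumann algebras and a non-commutative Radon–Nikodym theorem with a chain rule, *Pacific J. Math.* 50 (1974).
2. J.-C. Birget, A. Yu. Olshanskii, E. Rips, M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, *Ann. of Math.* 156 (2002).
3. M. Chapman, T. Vidick, H. Yuen, Efficiently stable presentations from error-correcting codes, arXiv:2311.04681.
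4. R. Cleve, L. Liu, W. Slofstra, Perfect commuting-operator strategies for linear system games, *J. Math. Phys.* 58 (2017).
5. R. Cleve, R. Mittal, Characterization of binary constraint system games, *ICALP* 2014.
6. A. Connes, Classification of injective factors, *Ann. of Math.* 104 (1976).
7. U. Feige, J. Kilian, Two-prover protocols—low error at affordable rates, *SIAM J. Comput.* 30 (2000).
8. M. Gao, T. Yu, L. Zhi, An explicit counterexample to Tsirelson's problem via a linear system game, arXiv:2610.10248.
9. G. Higman, Subgroups of finitely presented groups, *Proc. Roy. Soc. London Ser. A* 262 (1961).
10. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, MIP\* = RE, arXiv:2001.04383.
11. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, Quantum soundness of testing tensor codes, *Discrete Analysis* (2022).
12. R. C. Lyndon, P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977 (for the normal form and embedding theorems for amalgams and HNN extensions used in Lemma 5.2).
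13. J. Lin, MIP$^{co}$ = coRE, preprint, 2025.
14. J. Lin, Tracial embeddable strategies: lifting MIP\* tricks to MIP$^{co}$, arXiv:2304.01940.
15. A. Marrakchi, M. de la Salle, Almost synchronous correlations and Tomita–Takesaki theory, arXiv:2307.08129.
16. A. Mehta, W. Slofstra, Y. Zhao, Positivity is undecidable in tensor products of free algebras, arXiv:2312.05617.
17. M. Navascués, S. Pironio, A. Acín, A convergent hierarchy of semidefinite programs characterizing the set of quantum correlations, *New J. Phys.* 10 (2008).
18. N. Ozawa, Noncommutative real algebraic geometry of Kazhdan's property (T), *J. Inst. Math. Jussieu* 15 (2016).
19. M. de la Salle, Spectral gap and stability for groups and non-local games, arXiv:2204.07084.
20. W. Slofstra, Tsirelson's problem and an embedding theorem for groups arising from non-local games, *J. Amer. Math. Soc.* 33 (2020).
21. W. Slofstra, The set of quantum correlations is not closed, *Forum Math. Pi* 7 (2019).
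22. A. Taller, T. Vidick, Approximating the quantum value of an LCS game is RE-hard, preprint, 2025.
23. T. Vidick, Almost synchronous quantum correlations, *J. Math. Phys.* 63 (2022).
24. LIN-MIP\* = RE, preprint, arXiv:2612.47621.
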